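\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\title[Generic loss of analyticity in a half space]{Generic Double Exponential Loss of Analyticity for the Euler Equations in a Half Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\def\curl{\mathop{\rm curl}\nolimits}
\def\Re{\mathop{\rm Re}\nolimits}
\def\Xax{X^{\rm ax}}
\def\eps{\varepsilon}
\def\NN{\mathcal N}

\begin{document}

\begin{abstract}
We show that the radius of analyticity of a Baire-generic solution of the Euler equations in the half plane decays at essentially the fastest possible rate: for any nondecreasing $h(t)=o(t)$, it lies below $\exp(-e^{h(t)})$ on a set of times of upper density one. The condition on $h$ is sharp. In the three-dimensional half space we prove the same with $h(t)=t^{1/50}$ for generic finite energy axisymmetric flows without swirl, which are global and whose vorticity grows at most polynomially. A generic flow without symmetry either blows up or loses analyticity at this rate. In particular, the bound in terms of the vorticity proposed by Kukavica and Vicol fails generically for planar and for swirl-free flows. The results hold in every Gevrey class.
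\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Let $\Omega=\{x\in{\mathbb R}^d:x_d>0\}$, where $d=2$ or $3$. The velocity $u$ and the pressure $p$ of an ideal incompressible fluid filling $\Omega$ obey
\begin{align}
&\partial_t u+(u\cdot\nabla)u+\nabla p=0\ \mbox{ in }\Omega,\tag{E.1}\label{E1}\\
&\nabla\cdot u=0\ \mbox{ in }\Omega,\tag{E.2}\label{E2}\\
&u_d=0\ \mbox{ on }\partial\Omega,\tag{E.3}\label{E3}\\
&u(0)=u_0.\tag{E.4}\label{E4}
\end{align}
A smooth Sobolev datum generates a unique smooth solution on a maximal interval $[0,T_*)$, and the solution continues as long as $\int_0^t\|\curl u\|_{L^\infty}$ is finite (cf.~\cite{BKM,KV}). Real-analytic data remain analytic up to $T_*$ \cite{BB,KV}. This paper is concerned with how fast the radius of analyticity $\tau(t)$ actually shrinks for a typical solution.

Kukavica and Vicol \cite{KV} proved, in the analytic and Gevrey classes, that
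\begin{equation}\label{eq:KV}
\tau(t)\ge\frac1{C(u_0)(1+t)}\exp\Big(-C\int_0^t\|\nabla u\|_{L^\infty}\Big).
\end{equation}
For $d=2$ this gives the double exponential lower bound of Bardos, Benachour, and Zerner \cite{BBZ}. They asked \cite[Remark~2]{KV} whether $\nabla u$ may be replaced by $\curl u$ in \eqref{eq:KV}, which would make the decay of planar flows at most exponential. The explicit examples of a shrinking radius, based on shear flows \cite{BT,CKV}, decay only algebraically.

More is known about the growth of finitely many derivatives. Kiselev and \v Sver\'ak \cite{KS} found solutions in the disc whose vorticity gradient grows double exponentially, and Zlato\v s \cite{Z} did so in the half plane. These solutions are odd, and so form a very thin set. Yudovich conjectured that loss of smoothness is typical (cf.~\cite{Y}). Alazard and Said \cite{AS} confirmed this on the torus and the plane in the sense of Baire category, with no rate. For linear growth in the half plane see \cite{CS}, and for recent examples in the plane see \cite{CZ}.

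We prove that nearly maximal loss is the generic behavior in the half plane (Theorem~\ref{thm:2D}). This gives Yudovich's conjecture there with the optimal rate, for the vorticity gradient as well as for the radius of analyticity. In three dimensions we prove a generic stretched double exponential loss (Theorems~\ref{thm:ax} and~\ref{thm:3D}). The question of \cite{KV} thus has a negative answer in both dimensions, even if all constants may depend on the datum.

There are two main difficulties. First, a function with large derivatives may be entire, so growth of norms does not bound $\tau(t)$ from above. We show that generically, and at all times simultaneously, $\tau(t)$ is bounded by the factor by which the flow compresses the boundary. Secondly, the mechanism of \cite{KS,Z} needs a reflection symmetry to keep two values of the vorticity on opposite sides of a stagnation point. A finite energy flow in three dimensions has to be bent into a ring, which destroys this symmetry. We replace it by a shear. The mechanism is placed at the bottom of a stable layer of nearly uniform vorticity, whose shear sweeps the ejected fluid to the correct side.

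Section~\ref{sec:thm} contains the statements. In Section~\ref{sec:proof} we deduce them from four lemmas. The upper bound on the radius is proven in Section~\ref{sec:radius}, the compression estimate in Section~\ref{sec:corner}, and the ring is constructed in Section~\ref{sec:ring}.

\section{Main Theorems}\label{sec:thm}

Fix $s\ge1$ and $\rho>0$. Let $X$ be the Banach space of real vector fields which satisfy \eqref{E2}--\eqref{E3} and
\[
\|v\|_X=\sum_\alpha\frac{\rho^{|\alpha|}}{|\alpha|!^s}\|\partial^\alpha v\|_{L^2(\Omega)}<\infty .
\]
Up to a change of $\rho$, these are the finite energy fields in the spaces of \cite{KV}. As in that paper, the radius $\tau(t)$ is the supremum of all $\tau>0$ such that, for some $M$,
\begin{equation}\label{eq:gev}
|\partial^\alpha u(x,t)|\le M|\alpha|!^s\tau^{-|\alpha|}\quad\mbox{for all $x\in\Omega$ and all $\alpha$.}
\end{equation}
No restriction is placed on $M$, so for $s=1$ this is the true radius of uniform analyticity. A property is \emph{generic} if it holds on a dense $G_\delta$ set. Given a nondecreasing $h\colon[0,\infty)\to[0,\infty)$, we say that a global solution \emph{loses analyticity at the rate $h$} if there are $t_n\to\infty$ with
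\[
\tau(t)\le\exp\big(-e^{h(t)}\big)\quad\mbox{for all }t\in[t_n,nt_n].
\]

\begin{theorem}\label{thm:2D}
Let $d=2$ and $h(t)=o(t)$. For generic $u_0\in X$, the solution of \eqref{E1}--\eqref{E4} loses analyticity at the rate $h$, and
\[
\|\nabla\curl u(t)\|_{L^\infty}\ge\exp\big(e^{h(t)}\big)
\]
along a sequence of times tending to infinity.
\end{theorem}

\begin{remark}
The theorem is false for $h(t)=ct$, for every $c>0$. Indeed, \eqref{eq:KV} and the classical bound $\|\nabla u(t)\|_{L^\infty}\le Ce^{Ct}$ give $\tau(t)\ge\exp(-Ce^{Ct})$ uniformly on the unit ball of $X$. By scaling, $\tau(t)\ge\exp(-Ce^{C\eps t})$ on the ball of radius $\eps$.
\end{remark}

For $d=3$, let $\Xax\subset X$ be the closed subspace of fields which are axisymmetric about the $x_3$-axis and have no swirl.

\begin{theorem}\label{thm:ax}
For generic $u_0\in\Xax$, the solution is global, satisfies $\|\curl u(t)\|_{L^\infty}\le C(1+t)^{4/3}$, and loses analyticity at the rate $h(t)=t^{1/50}$.
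\end{theorem}

\begin{theorem}\label{thm:3D}
Let $d=3$. For generic $u_0\in X$, either $T_*<\infty$ or the solution loses analyticity at the rate $h(t)=t^{1/50}$.
\end{theorem}

\begin{remark}
The bound \eqref{eq:KV} with $\curl u$ in place of $\nabla u$ would give $\tau(t)\ge ce^{-Ct}$ in Theorem~\ref{thm:2D}, and $\tau(t)\ge c\exp(-Ct^{7/3})$ in Theorem~\ref{thm:ax}. It therefore fails generically in both settings.
\end{remark}

\begin{remark}
The three-dimensional results fall short of a complete answer in two respects. The exponent $1/50$ is not optimal. In $\Xax$ the a priori bounds exclude only exponents above $7/3$, and the underlying rate $t^{4/3}$ is attained by the colliding rings of \cite{DJMW}. Also, we do not decide whether $T_*<\infty$ occurs for analytic data in the half space. Blowup is known for smooth data in a cylinder \cite{CH} and in ${\mathbb R}^3$ \cite{O}.
\end{remark}

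\section{Proofs of Theorems~\ref{thm:2D}, \ref{thm:ax}, and \ref{thm:3D}}\label{sec:proof}

We use freely that $\{u_0:T_*>t\}$ is open in $X$, and that on this set the solution depends continuously on $u_0$ in $C([0,t];H^m)$ for every $m$. The flow map $\Phi_t$ preserves $\partial\Omega$. For distinct $a,b\in\partial\Omega$, let
\[
\Lambda_{a,b}(t)=\frac{|a-b|}{|\Phi_t(a)-\Phi_t(b)|},\qquad\Lambda(t)=\sup_{a,b}\Lambda_{a,b}(t)\le\exp\int_0^t\|\nabla u\|_{L^\infty}.
\]
The first lemma, proven in Section~\ref{sec:radius}, turns compression into loss of analyticity.

\begin{lemma}\label{lem:radius}
There is $C_0=C_0(s)$ such that for generic $u_0\in X$, and also for generic $u_0\in\Xax$, we have $\tau(t)\le C_0\rho/\Lambda(t)$ for all $t\in[0,T_*)$.
\end{lemma}

The second is an analytic version of the example in \cite{Z}. It is proven in Section~\ref{sec:corner}.

\begin{lemma}\label{lem:planar}
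Let $d=2$. There are $v_0\in X$, $a,b\in\partial\Omega$, and $c>0$ such that the solution with datum $v_0$ satisfies $\Lambda_{a,b}(t)\ge\exp(e^{ct}-1)$ for all $t\ge0$.
\end{lemma}

The last two are proven in Section~\ref{sec:ring}. We write $r=(x_1^2+x_2^2)^{1/2}$.

\begin{lemma}\label{lem:ax}
{\rm(a)} Every $u_0\in\Xax$ generates a global solution. It satisfies $|u|\le C(1+r)^{1/4}$, where $C$ depends only on bounds for $\|u_0\|_{L^2}$ and $\|r^{-1}\curl u_0\|_{L^\infty}$, and $\|\curl u(t)\|_{L^\infty}\le C(u_0)(1+t)^{4/3}$.

{\rm(b)} The data satisfying $|\curl u_0|\le Cre^{-|x|}$ for some $C$ are dense in $\Xax$.
\end{lemma}

\begin{lemma}\label{lem:ring}
Let $u_0$ be as in Lemma~\ref{lem:ax}{\rm(b)}. For every large $T$ there are $v_0\in\Xax$ with $\|v_0\|_X\le C/T$, and $a,b\in\partial\Omega$, such that the solution with datum $u_0+v_0$ satisfies
\[
\Lambda_{a,b}(t)\ge\exp\big(e^{cT^{-44}t}-1\big),\qquad0\le t\le T^{45}.
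\]
The constants $c,C>0$ do not depend on $T$.
\end{lemma}

We prove the three theorems together, with $h(t)=t^{1/50}$ if $d=3$. Let $\mathcal O_n$ be the set of data for which there are $t_n\ge n$ and $a,b\in\partial\Omega$ such that $T_*>nt_n$ and
\[
\min_{[t_n,nt_n]}\Lambda_{a,b}>(1+C_0\rho)\exp\big(e^{h(nt_n)}\big).
\]
This set is open. By Lemma~\ref{lem:radius}, all data in $\bigcap_n\mathcal O_n$ outside a meager set lose analyticity at the rate $h$.

Apply Lemma~\ref{lem:ring} and take $nt_n=T^{45}$. Since $h(T^{45})=T^{9/10}=o(T)$, we have $u_0+v_0\in\mathcal O_n$ for large $T$. Thus $\mathcal O_n\cap\Xax$ is dense in $\Xax$, which proves Theorem~\ref{thm:ax}.

In particular $0\in\overline{\mathcal O_n}$ when $d=3$. The same is true when $d=2$: with $v_0$ from Lemma~\ref{lem:planar}, the datum $\eps v_0$ has $\Lambda_{a,b}(t)\ge\exp(e^{c\eps t}-1)$, and hence lies in $\mathcal O_n$ for every $\eps>0$.

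We now place these small data far away, as in \cite{BL,CZ}. Let $u$ be any global solution with datum in $X$, and let $v$ be a solution with datum $v_0\in\mathcal O_n$. Put $v^j=v(\cdot-je_1)$. The error $u\cdot\nabla v^j+v^j\cdot\nabla u$ tends to $0$ in $C([0,nt_n];H^4)$ as $j\to\infty$. By the usual energy estimate, for large $j$ the solution with datum $u_0+v_0^j$ exists on $[0,nt_n]$, and differs from $u+v^j$ by $o(1)$ in $H^3$. As $u$ vanishes at infinity, the trajectories issuing from $a+je_1$ and $b+je_1$ converge, after translation, to those of $v$. Hence $u_0+v_0^j\in\mathcal O_n$ for large $j$.

It follows that all data with $T_*=\infty$ lie in $\overline{\mathcal O_n}$. Those outside $\bigcap_n\mathcal O_n$ belong to the meager set $\bigcup_n\partial\mathcal O_n$. This proves Theorem~\ref{thm:3D} and the first part of Theorem~\ref{thm:2D}.

For the second part, use $h(t)+\sqrt t$ in place of $h$. The logarithmic inequality of \cite{BKM} gives
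\[
e^{h(t_n)+\sqrt{t_n}}\le\log\Lambda(t_n)\le C(u_0)\,t_n\Big(1+\max_{t\le t_n}\log_+\|\nabla\curl u(t)\|_{L^\infty}\Big).
\]
The times at which these maxima are attained form the required sequence.\qed

\section{The radius estimate}\label{sec:radius}

Deducing Eulerian growth from Lagrangian deformation by a small perturbation is an idea of Koch \cite{Ko}, which was combined with Baire's theorem in \cite{AS}. Our perturbation is a short wave packet (cf.~\cite{LH}) of exponentially small amplitude. A counting argument allows us to treat all times at once.

\begin{proof}[Proof of Lemma~\ref{lem:radius}]
Fix $M,\tau>0$, a compact time interval $I$, a point $a\in\partial\Omega$, and unit vectors $\xi,e$ tangent to $\partial\Omega$. Let $\mathcal U$ be the open set of data with $T_*>\max I$ and
\[
\mu(t):=\xi\cdot(D\Phi_t(a))^{-1}e>C_0\rho/\tau\quad\mbox{for all }t\in I.
\]
Let $\mathcal F\subset\mathcal U$ be the relatively closed subset on which \eqref{eq:gev} holds for some $t\in I$. Countably many such sets cover all data which violate the lemma. In $\Xax$ it suffices to take $a=(r_0,0,0)$ with $r_0>0$, and $\xi=e=e_1$, because the Lipschitz constant of a radial diffeomorphism of the plane is the supremum of its radial derivative. We assume that $\mathcal F$ contains a ball centered at $u_0$, and derive a contradiction. Constants below are independent of the large parameter $k$, and are uniform for times up to $\max I$.

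\emph{Step 1: The packet.} Let $\varphi\ne0$ be a Schwartz function, odd in $x_d$, with spectrum in the unit ball. Set
\[
\Psi=e^{ik\xi\cdot x}\varphi(k^{1/2}(x-a)),\qquad w_0=c_k\big((\xi\cdot\nabla\Psi)e_d-(\partial_d\Psi)\xi\big),
\]
with $c_k>0$ chosen so that $\|w_0\|_{L^2}=1$. This field satisfies \eqref{E2}--\eqref{E3} and $\|w_0\|_{L^{3/2}}\le C$.

When working in $X$, let $\Pi$ be the identity. In $\Xax$, let $\Pi$ be the average over the group $O(2)$, which is the orthogonal projection onto axisymmetric fields without swirl. The spectrum of $\Pi w_0$ lies in the ball of radius $2k$, so
\begin{equation}\label{eq:eps}
\|\Pi w_0\|_X\le\sum_{m}\frac{(8\rho k)^m}{m!^s}\le\eps^{-1/2},\qquad\mbox{where }\eps:=\exp\big(-2s(8\rho k)^{1/s}\big).
\end{equation}
We may choose $\varphi$ so that
\begin{equation}\label{eq:Pi}
\|\Re(\beta\,\Pi w_0)\|_{L^2}\ge ck^{-1/4}\quad\mbox{for all }\beta\in{\mathbb C}\mbox{ with }|\beta|=1 .
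\end{equation}
If $\Pi$ is the identity, this is clear, since $w_0$ and $\bar w_0$ are orthogonal. Otherwise, take $r=r_0+k^{-1/2}y_1$ and $x_3=k^{-1/2}y_3$, and write the angle of rotation as $k^{-1/2}y_2/r_0$. Locally uniformly in $(y_1,y_3)$,
\[
(\Pi w_0)_3=c'k^{1/4}e^{ikr}\Big(\int\varphi(y)e^{-iy_2^2/2r_0}dy_2+o(1)\Big),\qquad c'\ne0.
\]
Choose $\varphi$ so that the integral does not vanish identically. Integration over a solid torus of volume comparable to $k^{-1}$ then gives \eqref{eq:Pi}.

\emph{Step 2: The linearized flow.} Let $w$ satisfy \eqref{E2}--\eqref{E3} and
\begin{equation}\label{eq:lin}
\partial_tw+u\cdot\nabla w+w\cdot\nabla u+\nabla\pi=0,\qquad w(0)=w_0 .
\end{equation}
The bracket of two fields satisfying \eqref{E2}--\eqref{E3} satisfies them as well. Hence $-\nabla\pi$ is the gradient part of $2w\cdot\nabla u$, and $\|\nabla\pi\|_{L^p}\le C\|w\|_{L^p}$ for $1<p<\infty$. Thus \eqref{eq:lin} preserves $L^p$ norms up to constant factors. It commutes with $\Pi$, and $\|w(t)\|_{H^3}\le Ck^3$.

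Fix $t_0\in I$ and put $\mu=\mu(t_0)$. Let $Y$ solve $\partial_tY+u\cdot\nabla Y=Y\cdot\nabla u$ with $Y(t_0)\equiv e$. Then $Y$ is bounded with all its derivatives, it satisfies \eqref{E2}--\eqref{E3}, and $\xi\cdot Y(a,0)=\mu$. The field
\[
Z=Y\cdot\nabla w-w\cdot\nabla Y-ik\mu w
\]
satisfies \eqref{E2}--\eqref{E3} and $\|Z(0)\|_{L^2}\le Ck^{1/2}$. Since $Y\cdot\nabla$ commutes with $\partial_t+u\cdot\nabla$,
\[
\partial_tZ+u\cdot\nabla Z+Z\cdot\nabla u+\nabla(Y\cdot\nabla\pi-ik\mu\pi)=O(|w|+|\nabla\pi|).
\]
The energy estimate yields $\|(e\cdot\nabla-ik\mu)w(t_0)\|_{L^2}\le Ck^{1/2}$.

Let $P=\chi(e\cdot\nabla/ik\mu)$, where $\chi\in C_c^\infty(1/2,2)$ is real and equals $1$ near $1$. This tangential multiplier is bounded on $L^p$ for $1\le p\le\infty$, uniformly in $k$, and $\|(1-P)w(t_0)\|_{L^2}\le Ck^{-1/2}$. For $|\beta|=1$, the field $W=\Re(\beta\,\Pi w(t_0))$ satisfies
\[
\|W\|_{L^2}^2=\Re\langle W,\beta w(t_0)\rangle\le C\|PW\|_{L^2}+Ck^{-1/2}\|W\|_{L^2}.
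\]
By \eqref{eq:Pi} we have $\|W\|_{L^2}\ge ck^{-1/4}$, and so $\|PW\|_{L^2}\ge ck^{-1/2}$. Since $\|PW\|_{L^{3/2}}\le C$, interpolation gives
\begin{equation}\label{eq:PW}
\|P\Re(\beta\,\Pi w(t_0))\|_{L^\infty}\ge ck^{-2}.
\end{equation}

\emph{Step 3: Counting.} For $\zeta\in{\mathbb C}$ with $|\zeta|\le1$, let $u^\zeta$ be the solution with datum $u_0+\eps\Re(\zeta\,\Pi w_0)$. By \eqref{eq:eps} these data lie in $\mathcal F$ for large $k$, so $u^\zeta$ satisfies \eqref{eq:gev} at some time $t_\zeta\in I$. The unit disc contains $\lceil\eps^{-3}\rceil$ points with mutual distances at least $c\eps^{3/2}$. Two of them satisfy
\[
|t_\zeta-t_{\zeta'}|\le C\eps^3,\qquad\delta:=\eps|\zeta-\zeta'|\ge c\eps^{5/2}.
\]
The difference $u^\zeta-u^{\zeta'}$ solves the equation in \eqref{eq:lin} with $u$ replaced by $(u^\zeta+u^{\zeta'})/2$, which is within $C\eps k^3$ of $u$ in $H^3$. It is therefore within $C\delta\eps k^6$ of $\delta\Re(\beta\,\Pi w)$ in $H^2\subset L^\infty$, where $\beta=(\zeta-\zeta')/|\zeta-\zeta'|$. Moreover, $\partial_tu^{\zeta'}$ is uniformly bounded. Taking $t_0=t_\zeta$ in \eqref{eq:PW}, we obtain
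\begin{equation}\label{eq:G}
\|PG\|_{L^\infty}\ge c\eps^{5/2}k^{-2},\qquad\mbox{where }G=u^\zeta(t_\zeta)-u^{\zeta'}(t_{\zeta'}).
\end{equation}
On the other hand, Bernstein's inequality and \eqref{eq:gev} give, for every $m$,
\[
\|PG\|_{L^\infty}\le C\Big(\frac{C_1}{k\mu}\Big)^m\|(e\cdot\nabla)^mG\|_{L^\infty}\le CM\Big(\frac{2C_1m^s}{C_0\rho k}\Big)^m,
\]
with $C_1$ absolute. Let $m=\lceil3\log(1/\eps)\rceil$, so that $m^s\le C(s)\rho k$. If $C_0(s)$ is large enough, the right side is at most $CM\exp(-m)\le CM\eps^3$. This contradicts \eqref{eq:G} as $k\to\infty$.
\end{proof}

\section{The compression estimate}\label{sec:corner}

Here $y,z$ denote points of the upper half plane, and $B_\ell$ is the half disc of radius $\ell$ centered at $0$. For $f\in L^1\cap L^\infty$, let $v=Kf$ be the half plane Biot--Savart velocity, with $\partial_1v_2-\partial_2v_1=f$. The following form of the key lemma of \cite{KS} requires no symmetry.

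\begin{lemma}\label{lem:key}
With an absolute constant $C_K$ we have
\[
\big|Kf(y)-Kf(0)-\lambda_f(|y|)(-y_1,y_2)\big|\le C_K\|f\|_{L^\infty}|y|,\quad\lambda_f(\ell)=-\frac2\pi\int_{|z|>\ell}\frac{z_1z_2}{|z|^4}f\,dz.
\]
\end{lemma}

\begin{proof}
Extend $f$ oddly in $z_2$. In complex notation, $v_1-iv_2=\frac1{2\pi i}\int f(z)(y-z)^{-1}dz_1dz_2$. The region $|z|\le2|y|$ contributes $O(\|f\|_{L^\infty}|y|)$ to $v(y)$ and to $v(0)$. Elsewhere, $(y-z)^{-1}+z^{-1}=-yz^{-2}+O(|y|^2|z|^{-3})$. The leading term integrates to $-\lambda_f(2|y|)y$, and $|\lambda_f(2|y|)-\lambda_f(|y|)|\le\|f\|_{L^\infty}$.
\end{proof}

The next lemma isolates the moving trapezoid argument of \cite{KS}, in the self-sustaining form found in \cite{Z}.

\begin{lemma}\label{lem:corner}
Given $A\ge1$ and $\kappa_0\in(0,1]$, there are $a_0\in(0,1/9)$ and $c>0$ with the following property, for every $T>0$. Let $V$ be a smooth vector field on $\overline{B_1}\times[0,T]$, tangent to $\{y_2=0\}$, with $V(0,t)=0$. Let $0\le g\le1$ be continuous, and set
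\[
\lambda(\ell,t)=\frac2\pi\int_{\ell<|z|<1}\frac{|z_1|z_2}{|z|^4}g(z,t)\,dz .
\]
Assume that
\begin{enumerate}
\item[(i)] $|V(y,t)-\lambda(|y|,t)(-y_1,y_2)|\le A|y|$ whenever $a_0^{\exp T}\le|y|\le1$;
\item[(ii)] $g\ge\kappa_0$ along the trajectories of $V$ in $B_1$ which start in
\[
S=\{a_0\le-y_1\le1/3,\ 0\le y_2\le2|y_1|\}.
\]
\end{enumerate}
Then the trajectory starting at $(-a_0,0)$ satisfies $|y(t)|\le a_0\exp(1-e^{ct})$ on $[0,T]$.
\end{lemma}

\begin{proof}
Note that $0\le\lambda(\ell)-\lambda(\ell')\le\log(\ell'/\ell)$ for $\ell\le\ell'\le1$. Write $\ell=-y_1$ and $m=y_2/\ell$. By (i), where $a_0^{\exp T}\le\ell\le1/3$ and $m\le2$, trajectories satisfy
\begin{equation}\label{eq:lm}
|\dot\ell/\ell+\lambda(\ell)|\le B,\qquad\dot m\ge2m\lambda(\ell)-B,\qquad\mbox{with }B=13A .
\end{equation}
Let $\gamma=\kappa_0/2\pi$. Choose $B'>B$ such that $\gamma\sigma+B'e^{-\sigma}>2B+1$ for all $\sigma\ge0$. Define $a(t)$ and $b(t)$ by
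\[
\dot a/a=-\lambda(a)+2B,\quad a(0)=a_0,\qquad\dot b/b=-\lambda(b)-B',\quad b(0)=1/3,
\]
so that $a(t)\ge a_0^{\exp t}$ and $b(t)\le1/3$. Let
\[
S_t=\{a\le\ell\le b,\ 0\le m\le2-\ell/b\},\qquad N(t)=\log(b/a).
\]
We take $a_0$ so small that $\gamma N(0)/2>1+2B+B'$.

Suppose that at some time $N\ge N(0)$ and $g\ge\kappa_0$ on $S_t$. For $a\le\ell\le b$, the set $S_t$ contains the sector $\{2\ell<|z|<b,\ z_2\le-z_1\}$, and therefore
\begin{equation}\label{eq:gain}
\lambda(\ell)-\lambda(b)\ge\gamma\log(b/\ell)-1 .
\end{equation}
In particular $\dot N>\gamma N/2$. By \eqref{eq:lm}, the ratio $\ell/a$ strictly decreases along trajectories on the side $\ell=a$, and $\ell/b$ strictly increases on the side $\ell=b$. On the top side $m\ge1$, so \eqref{eq:lm} and \eqref{eq:gain} give
\[
\frac d{dt}\Big(m+\frac\ell b\Big)\ge\lambda(\ell)-2B+B'\frac\ell b>0 .
\]
Thus trajectories strictly exit through these three sides, and the bottom is invariant. The strict inequalities persist for a short time, during which no trajectory enters $S_t$. Since $S_0\subset S$, assumption (ii) and continuity show that the supposition holds on all of $[0,T]$.

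Hence $N(t)\ge N(0)e^{\gamma t/2}$. As $N(0)\ge1$, we get $a(t)\le\frac13e^{-N(t)}\le a_0\exp(1-e^{\gamma t/2})$. The trajectory starting at $(-a_0,0)$ stays in $0<\ell\le a(t)$.
\end{proof}

We also need to pass from the vorticity to the velocity in analytic norms. Suppose that $\varpi$ is a scalar ($d=2$) or a horizontal divergence-free field ($d=3$), with $\|x_d\varpi\|_{L^2}\le M$ and $\|\partial^\alpha\varpi\|_{L^2}\le M|\alpha|!N^{|\alpha|}$ for all $\alpha$, where $N\ge1$. Then the finite energy field $v$ satisfying \eqref{E2}--\eqref{E3} and $\curl v=\varpi$ obeys
\begin{equation}\label{eq:divcurl}
\|\partial^\alpha v\|_{L^2}\le CM|\alpha|!(CN)^{|\alpha|}.
\end{equation}
For $\alpha=0$ this follows from Hardy's inequality applied to the stream function, which vanishes on $\partial\Omega$. For tangential $\alpha$ we have $\|\nabla\partial^\alpha v\|_{L^2}=\|\partial^\alpha\varpi\|_{L^2}$. The general case follows by induction on $\alpha_d$, since $\partial_dv$ is a fixed linear combination of $\varpi$ and of tangential derivatives of $v$. By \eqref{eq:divcurl}, for $L=C(\rho)N$,
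\begin{equation}\label{eq:dilate}
\|Lv(\cdot/L)\|_X\le CML^{1+d/2}.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:planar}]
Take $\omega_0=-\tanh(x_1/a_0)e^{-|x|^2}$. The vorticity $\omega$ remains odd in $x_1$ and nonnegative for $x_1<0$, the origin is fixed, $|\omega|\le1$, and $\|\omega\|_{L^1}\le2$. Also $\omega_0\ge1/4$ on $S$. By Lemma~\ref{lem:key}, Lemma~\ref{lem:corner} applies for every $T$, with $g=|\omega|$, $\kappa_0=1/4$, and $A=C_K+1$. This determines $a_0$. By \eqref{eq:dilate}, a spatial dilation of this solution has its datum in $X$, and dilation does not change the ratios $\Lambda_{a,b}$.
\end{proof}

\section{The vortex ring}\label{sec:ring}

Write $z=x_3$. For an axisymmetric field without swirl let $\omega=\partial_ru_z-\partial_zu_r$, so that $\curl u=-\omega e_\theta$. The Euler flow transports $\omega/r$ and preserves the measure $r\,dr\,dz$. We use two facts about smooth decaying fields of this type which satisfy \eqref{E2}--\eqref{E3}. Reflecting across $\partial\Omega$ and integrating the Biot--Savart bound $|x-x'|^{-2}$ in the angle gives
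\begin{equation}\label{eq:BS}
|u(r,z)|\le C\iint\frac{|\omega(r',z')|}{|(r,z)-(r',z')|}\,dr'dz' .
\end{equation}
Integration by parts gives, whatever the sign of $\omega$ (cf.~\cite{CJ}),
\begin{equation}\label{eq:sink}
\iint\omega u_z\,dr\,dz=-\frac12\int u_z(0,z)^2dz-\iint\frac{u_r^2}r\,dr\,dz\le0 .
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:ax}]
(a) The rate $t^{4/3}$ is due to \cite{LJ} (see also \cite{SWZ}), and we recall a short argument. On the ball $B=B(x,\ell)$, the reflected field satisfies
\[
|u(x)|\le C\ell^{-3/2}\|u\|_{L^2(B)}+C\ell\|\curl u\|_{L^\infty(B)}.
\]
For $\ell\le1$, axisymmetry and conservation of energy give $\|u\|_{L^2(B)}^2\le C\ell/(1+r)$, and $|\curl u|\le C(1+r)$ on $B$. The choice $\ell=(1+r)^{-3/4}$ yields the velocity bound. Hence, along trajectories,
\begin{equation}\label{eq:reach}
\big|(1+r(t))^{3/4}-(1+r(0))^{3/4}\big|\le Ct .
\end{equation}
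Since $\omega/r$ is transported, and both $\omega_0$ and $\omega_0/r$ are bounded, the vorticity bound and global existence follow.

(b) Write $u_0=\curl\Psi$, where $\Psi\in L^6$ is azimuthal and vanishes on $\partial\Omega$. For tangential $\alpha$ we have $\|\nabla\partial^\alpha\Psi\|_{L^2}=\|\partial^\alpha u_0\|_{L^2}$, and $\partial_z\Psi=(u_{0,2},-u_{0,1},0)$. So the series defining $\|\Psi\|_X$ converges once the term $\alpha=0$ is omitted. Let $\chi_\delta=e^{-\delta^2|x|^2}$. By the Leibniz rule and dominated convergence,
\[
\curl(\chi_\delta\Psi)=\chi_\delta u_0+\nabla\chi_\delta\times\Psi\to u_0\quad\mbox{in $X$ as $\delta\to0$}.
\]
For the terms with no derivative on $\Psi$ we use that $\|\partial^\alpha\nabla\chi_\delta\|_{L^3}\le C(C\delta)^{|\alpha|}|\alpha|!$ and that $\nabla\chi_\delta\to0$ uniformly. These fields have the required decay.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ring}]
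Fix $\kappa\in(0,1/4)$ with $8C_K\kappa\le1$, and take $a_0$ from Lemma~\ref{lem:corner} with $A=4$ and $\kappa_0=\kappa/8$. Constants may depend on $\rho$ and $u_0$, but not on $T$. We set
\[
H=T^3,\qquad W=T^{12},\qquad R=T^{60},\qquad\eps=T^{-44}.
\]

\emph{Step 1: The datum.} Let
\[
\eta=\frac{r^2-R^2}{2R},\qquad\phi=z-H+\frac{H\eta^2}{W^2},\qquad F(y)=\frac1{1+e^{2Ty}} .
\]
Then $d\eta\,dz=(r/R)\,dr\,dz$ is the invariant measure. Define
\[
\bar q_1=F(\phi),\qquad\bar q_2=F(2+4\eta/a_0)\,F(\eta^2+z^2-1),
\]
and let $v$ be the field with $\omega=(r/R)(\bar q_1+\kappa\bar q_2)$. Thus $\bar q_1$ describes an annular layer on the boundary, of height $H$, width about $2W$, and radius $R$. The function $\bar q_2$ is a unit bump at its bottom, with $\iint\bar q_2\,d\eta\,dz\le2$.

Each of the three arguments of $F$ is a polynomial $\psi$ in $x$ with $|\partial^\alpha\psi|\le C(1+|\psi|)$ on $\Omega$. Hence, on the complex ball of radius $c/T$ about any $x\in\Omega$, the function $F(\psi)$ is holomorphic and bounded by $C\min(1,e^{-\psi(x)})$. By Cauchy's estimates, $\curl v=(\bar q_1+\kappa\bar q_2)(x_2,-x_1,0)/R$ satisfies the assumptions of \eqref{eq:divcurl} with $N=CT$ and $M=CH(HWR)^{1/2}=CT^{81/2}$. By \eqref{eq:dilate}, for a suitable $L=CT$ the field $v_0=\eps Lv(\cdot/L)$ satisfies $\|v_0\|_X\le C/T$.

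\emph{Step 2: The influence of $u_0$.} Consider the solution with datum $u_0+v_0$ for $t\le T/\eps=T^{45}$. Split $\omega/r$ into the transported parts coming from $u_0$ and from $v_0$, and let $U$ be the velocity generated by the first part.

The constant in \eqref{eq:reach} is independent of $T$, and $T^{45}=o((LR)^{3/4})$. So particles starting in $r\le LR/8$ stay in $r\le LR/4$. The part of $\curl U$ which they carry is $O(LR)$ in $L^1(\Omega)\cap L^\infty(\Omega)$. The remaining part is $O(e^{-LR/16})$ in both norms. By the Biot--Savart law, $|U|\le CLR$ everywhere, and $|U|\le C/(LR)$ for $r\ge LR/2$.

From now on we replace the solution $u$ by $(\eps L)^{-1}u(Lx,t/\eps)$, where $0\le t\le T$, and rescale $U$ in the same way. Then
\[
\omega=\frac rR(q_1+\kappa q_2)+\omega_U ,
\]
where $q_j$ is transported by $u$, and $q_j(0)=\bar q_j$. Trajectories satisfy $r(t)\le C(r(0)+R)$, we have $|U|\le T^C$ everywhere, and
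\begin{equation}\label{eq:U}
|U|\le CT^{-18},\qquad|\omega_U|\le e^{-2T}\qquad\mbox{for }r\ge R/2 .
\end{equation}
It remains to find two boundary points with $\Lambda_{a,b}(t)\ge\exp(e^{ct}-1)$ on $[0,T]$.

\emph{Step 3: Stability of the layer.} Let $\NN=\{|\eta|\le3W\}$. We claim that, for $t\le T$,
\begin{equation}\label{eq:stable}
|u|\le CH\log T,\qquad|u_z|+|u\cdot\nabla\phi|\le C\sqrt H\qquad\mbox{in }\NN .
\end{equation}
Put $\tilde q=q_1-\bar q_1+\kappa q_2$. Write $u=\bar u+\tilde u+U$, where $\bar u$ and $\tilde u$ have the vorticities $(r/R)\bar q_1$ and $(r/R)\tilde q$.

We use a rearrangement functional, as in the stability theory of monotone shear flows \cite{MP}. Let $\nu$ be the probability measure $-F'(y)dy$, so that $\bar q_1=\int1_{\{\phi<y\}}d\nu(y)$. Let $\Delta_y(t)$ be the symmetric difference of $\{\phi<y\}$ and its image under the flow. These two sets have equal measure, and thus
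\[
D(t):=\iint\phi\,(q_1-\bar q_1)\,d\eta\,dz=\iint\sigma\,d\eta\,dz,\qquad\mbox{where }\sigma=\int1_{\Delta_y}|\phi-y|\,d\nu(y)\ge0 .
\]
For every $\delta>0$,
\begin{equation}\label{eq:cake}
|q_1-\bar q_1|\le\nu\big((\phi-\delta,\phi+\delta)\big)+\sigma/\delta,
\end{equation}
and the first term on the right has integral at most $2\delta$ over each vertical line.

We have $D(0)=0$. Assume that on some interval $[0,t_1]\subset[0,T]$ we have $D\le H\log T$, and that the particles starting in $\{|\eta|\le2W\}$ stay in $\NN$. Then the restrictions of $q_1,q_2,\bar q_1$, and $\nabla\bar q_1$ to the complement of $\NN$ are $O(e^{-H})$ in $L^1\cap L^\infty$, even after multiplication by any fixed power of $1+r$. Their contributions to the estimates below are $O(e^{-T})$, and we absorb them in the constants.

A bounded function supported in $\NN$, with vertical integrals at most $m\ge1$, contributes $O(m\log T)$ to \eqref{eq:BS}. A bounded function with $L^1$ norm $m$ contributes $O(\sqrt m)$. Using \eqref{eq:cake} with $\delta=1$, we get
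\begin{equation}\label{eq:ubar}
|\bar u|\le CH\log T,\qquad|\tilde u|\le C(\log T+\sqrt D).
\end{equation}

The vertical component of $\bar u$ is much smaller. It vanishes on $\partial\Omega$ and solves
\[
\Delta\bar u_z=R^{-1}(2\bar q_1+r\partial_r\bar q_1)\quad\mbox{in }\Omega.
\]
In $\NN$ we have $|\partial_r\phi|\le CH/W$. Therefore the modulus of the right side has vertical integrals $O(H/W)$, and vertical first moments $O(H^2/W)$. The Green function of $\Omega$ is at most $C\min(|x-x'|^{-1},z'|x-x'|^{-2})$. Using the first bound at horizontal distances below $H$ and the second beyond, we find
\begin{equation}\label{eq:uz}
|\bar u_z|\le CH^2W^{-1}\log T .
\end{equation}

Since $\bar q_1$ is a function of $\phi$, we have $\iint\bar q_1\,u\cdot\nabla\phi\,d\eta\,dz=0$. By \eqref{eq:sink}, $\iint\tilde q\,\tilde u_z\,d\eta\,dz\le0$. Hence
\begin{align*}
\frac d{dt}\iint\phi\,\tilde q\,d\eta\,dz&=\iint\tilde q\,u\cdot\nabla\phi\,d\eta\,dz\le\iint|\tilde q|\big(|\bar u_z|+|U_z|+|u_r\partial_r\phi|\big)\,d\eta\,dz\\
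&\le C\frac{H^2\log T}W\Big(\delta W+\frac D\delta+1\Big)\le CT^{3/2}\log^2T,
\end{align*}
where we used \eqref{eq:U} and \eqref{eq:cake}--\eqref{eq:uz} with $\delta=(H/W)^{1/2}$. Initially $\iint\phi\tilde q\le C$, and $\phi\ge-H$ everywhere. It follows that
\[
D=\iint\phi\,\tilde q\,d\eta\,dz-\kappa\iint\phi\,q_2\,d\eta\,dz\le CT^{5/2}\log^2T+2\kappa H\le H .
\]
Also, particles in $\NN$ travel at most $CTH\log T=o(W)$. Both assumptions are improved, so they hold on $[0,T]$. Now \eqref{eq:stable} follows from \eqref{eq:U}, \eqref{eq:ubar}, and \eqref{eq:uz}.

\emph{Step 4: The velocity near the bump.} Let $(r_*(t),0)$ be the boundary trajectory with $r_*(0)=R$, so that $|r_*-R|\le CT^4\log T$. We use the coordinates $y=(r-r_*(t),z)$, in which particles move with the velocity $V=(u_r-\dot r_*,u_z)$.

By \eqref{eq:stable}, $\phi$ and $z$ change by at most $CT\sqrt H=o(H)$ along trajectories in $\NN$. On $B_{H/2}$ we have $\phi\le-H/2+1$. So the fluid found there started in $\{\phi\le-H/4\}$, and $|q_1-1|\le e^{-2T}$. Consequently the function
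\begin{equation}\label{eq:f}
f:=\Big(\omega-\frac rR\Big)1_{B_{H/2}}=\Big(\kappa\frac rRq_2+O(e^{-2T})\Big)1_{B_{H/2}}
\end{equation}
satisfies $\|f\|_{L^\infty}\le2\kappa$ and $\|f\|_{L^1}\le1$. In $B_{H/2}$, the planar field $w=V-Kf$ solves
\[
\partial_1w_2-\partial_2w_1=r/R,\qquad\partial_1w_1+\partial_2w_2=-u_r/r .
\]
Thus $\Delta w_2=1/R-\partial_2(u_r/r)$, with $w_2=0$ for $y_2=0$, and $|w_2|\le C\sqrt H$. The vorticity is bounded in $\NN$, so \eqref{eq:stable} and the local div-curl estimate give $\|u_r/r\|_{C^{1/2}(B_{H/2})}\le CHR^{-1}\log T$. The Schauder estimate at the scale $H$ yields
\[
\|\nabla w_2\|_{L^\infty(B_{H/4})}\le C\big(H^{-1/2}+H^{3/2}R^{-1}\log T\big)=o(1).
\]
The two equations then give $\partial_1w_1=o(1)$ and $\partial_2w_1=-1+o(1)$ in $B_{H/4}$. Recall that $V(0,t)=0$ and $2C_K\kappa\le1/4$. By Lemma~\ref{lem:key}, for large $T$,
\begin{equation}\label{eq:V}
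\big|V(y,t)-\lambda_f(|y|)(-y_1,y_2)+(y_2,0)\big|\le|y|/2,\qquad|y|\le H/4 .
\end{equation}

\emph{Step 5: The shear keeps the bump on one side.} Let $Q_t$ be the image under the flow of the compact set $\{\eta\le-a_0/4,\ \eta^2+z^2\le2\}$. Outside $Q_t$ we have $q_2\le e^{-2T}$. By \eqref{eq:stable}, $Q_t$ stays below the height $H/4$. On the vertical axis the strain in \eqref{eq:V} has no horizontal component, however large it is, and so
\[
V_1(0,y_2,t)\le-y_2/2<0\quad\mbox{for }0<y_2\le H/4 .
\]
Hence no particle of $Q_t$ can reach this axis from the left at a positive height. None can reach the origin, which is itself a trajectory. Therefore $Q_t\subset\{y_1<0\}$ for all $t\le T$.

Let $g=\kappa(r/R)(q_2-e^{-2T})_+$ on $\overline{B_1}$. Then $0\le g\le1$, and $g=0$ for $y_1\ge0$. By \eqref{eq:f}, the function $\lambda$ of Lemma~\ref{lem:corner} satisfies
\[
|\lambda_f(\ell)-\lambda(\ell)|\le\|f\|_{L^1}+Ce^{-2T}\log(1/\ell)\le2\qquad\mbox{for }a_0^{\exp T}\le\ell\le1 .
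\]
Together with \eqref{eq:V}, this gives assumption (i) with $A=4$. On $S$ we have initially $\eta\le-a_0/2$ and $\eta^2+z^2\le1$, so that $\bar q_2\ge1/4$. This gives (ii) with $\kappa_0=\kappa/8$. By Lemma~\ref{lem:corner}, the points $a=(R,0,0)$ and $b=(R-a_0,0,0)$ satisfy $\Lambda_{a,b}(t)\ge\exp(e^{ct}-1)$ on $[0,T]$. Undoing the scaling of Step~2 completes the proof.
\end{proof}

\end{document}
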